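\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\D}{\mathscr D}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\Q}{\mathsf Q}
\newcommand{\ic}{\int_\chi}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Sharp Correction to the Surface Tension]{Diffuse Interface Energies with Microscopic Heterogeneities: The Sharp Correction to the Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

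\begin{abstract}
We consider Allen--Cahn functionals whose coefficients are random, have a finite range of dependence, and vary on a scale $\delta$ much smaller than the interface width $\epsilon$. In every dimension $d\ge2$ we determine the leading correction to the homogenized surface tension, including its constant, as $\gamma=\delta/\epsilon\to0$. If $d\ge3$, the correction is of order $\gamma^2$ and is given by the energy of a second-order corrector. If $d=2$, it has the anomalous order $\gamma^{4/3}$: the interface bends to exploit the fluctuations of the medium, and the constant involves the ground state energy of a directed polymer in a Gaussian potential. The coefficients are merely measurable, their contrast is arbitrary, and the estimates are uniform in the size of the sample.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the energy
\[
\F_{\epsilon,\delta}(u;U)=\int_U\Big(\frac\epsilon2\,a(x/\delta)\nabla u\cdot\nabla u+\frac1\epsilon\,\theta(x/\delta)W(u)\Big)dx ,
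\]
where $W$ is a double-well potential and $(a,\theta)$ is a random medium. If $\gamma=\delta/\epsilon$ is held fixed and $\epsilon\to0$, the energy $\Gamma$-converges to an anisotropic perimeter, whose density $\sigma_\gamma$ is known only through a cell formula \cite{Morfe,Marziani}. For small $\gamma$, homogenization suggests the density
\[
\bar\sigma(e)=\sigma_W\big(\bar\theta\,e\cdot\bar ae\big)^{1/2},\qquad \sigma_W=\int_{-1}^1\sqrt{2W},
\]
where $\bar a$ is the homogenized matrix and $\bar\theta$ is the mean of $\theta$. Morfe and Wagner \cite{MW1} confirmed this when $\gamma$ is small enough in terms of $\epsilon$. For the random checkerboard their condition is $\gamma|\log\epsilon|^{1/d}\to0$. In \cite{MW2} they showed that when $d=1$ and this condition fails, the interface lowers its energy by moving to an atypical region. They expect the logarithm to be unnecessary when $d\ge2$.

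Behind these results is the question of how much energy an interface can extract from the fluctuations of the medium. We answer it to leading order:
\begin{equation}\label{E:intro}
\sigma_\gamma(e)=\bar\sigma(e)-\mathsf c(e)\,\gamma^\kappa+o(\gamma^\kappa),\qquad
\kappa=\begin{cases}4/3,&d=2,\\ 2,&d\ge3,\end{cases}
\end{equation}
and we identify $\mathsf c(e)$ in both cases.

\subsection{Assumptions}\label{S:assumptions}
Let $d\ge2$. The symmetric matrix field $a$ and the scalar field $\theta$ are measurable, and bounded above and below by positive constants. Their joint law is invariant under $\Z^d$-translations. They have a finite range of dependence: the $\sigma$-algebras $\mathcal F(U)$ and $\mathcal F(V)$ generated by the medium in $U$ and in $V$ are independent once $\operatorname{dist}(U,V)$ exceeds a fixed number. Random checkerboards, Poisson inclusions and periodic media are included. For a stationary field we write $\av\zeta=\E\int_{[0,1]^d}\zeta$.

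The potential $W\ge0$ is smooth, vanishes exactly at $\pm1$, and has $W''(\pm1)>0$. Thus $g=\sqrt{2W}$ is smooth on $[-1,1]$. Let $G'=g$. Let $q$ be the optimal profile, given by $q'=g(q)$ and $q(0)=0$, and put $w=W\circ q$.

We fix a unit vector $e$ and normalize
\[
\bar\theta=e\cdot\bar ae=1,\qquad\text{so that}\quad\bar\sigma(e)=\sigma_W.
\]
This is no restriction. Indeed, if $l=(e\cdot\bar ae/\bar\theta)^{1/2}$, a dilation shows that $\sigma_\gamma(e)=l\bar\theta\,\sigma'_{\gamma/l}(e)$, where $\sigma'$ belongs to the medium $(a/(e\cdot\bar ae),\theta/\bar\theta)$.

\subsection{Expansion of the Surface Tension}
Let $Q_R$ be an open cube of side $R$, centered at the origin, with a face normal to $e$. With $\F_\gamma=\F_{1,\gamma}$, set
\[
\sigma_{\gamma,R}=R^{1-d}\min\big\{\F_\gamma(u;Q_R)\ \big|\ u=q(x\cdot e)\text{ on }\partial Q_R\big\}.
\]
This is the cell problem for $\F_{\epsilon,\delta}$ in the unit cube when $R=1/\epsilon$, and $\sigma_\gamma(e)=\lim_{R\to\infty}\E\sigma_{\gamma,R}$.

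For $p\in\R^d$ let $\phi_p$ be the corrector. Its gradient is stationary with mean zero, and with $P_p=p+\nabla\phi_p$ the flux $j_p=aP_p$ is divergence free and has mean $\bar ap$. We drop the index when $p=e$. Two mean-zero scalar fields govern the expansion:
\begin{equation}\label{E:xieta}
\xi=\theta-P\cdot aP,\qquad \eta=\xi+2e\cdot(j-\bar ae)=\theta+e\cdot ae-\nabla\phi\cdot a\nabla\phi-2 .
\end{equation}

If $d\ge3$, let $\nabla\psi$ be the stationary, mean-zero, square-integrable gradient field with
\[
-\nabla\cdot a\nabla\psi=\xi .
\]
Its existence is shown in Section \ref{S:three}.

If $d=2$, let $\Q\ge0$ be the effective variance of $\eta$:
\begin{equation}\label{E:Q}
\Q\int f^2=\lim_{n\to\infty}n^{-2}\Var\int f(x/n)\eta(x)\,dx\qquad(f\in C_c^\infty(\R^2)).
\end{equation}
The limit exists by Lemma \ref{L:coupling}. Next, let $\mathsf W$ be white noise on $\R^2$. For compactly supported $h\in H^1(\R)$ put
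\[
B(t,y)=\int_0^t\!\int_\R w(s-y)\,\mathsf W(dt',ds),\qquad \BB(h)=-\int\partial_yB(t,h(t))\,h'(t)\,dt .
\]
Formally, $\BB(h)=\int\big(\partial_tB(t,h(t))-\partial_tB(t,0)\big)dt$ is the potential collected along the path $h$, relative to the straight path. The polymer constant
\begin{equation}\label{E:eW}
\mathsf e_W=-\lim_{T\to\infty}\frac1T\,\E\inf_{h\in H^1_0(0,T)}\Big\{\frac12\int_0^Th'^2+\BB(h)\Big\}
\end{equation}
depends only on $W$ and lies in $(0,\infty)$; see Appendix \ref{A:polymer}.

\begin{theorem}\label{T:main}
Under the assumptions of Section \ref{S:assumptions}, let
\[
\mathsf c=\begin{cases}
\mathsf e_W\,(\sigma_W\det\bar a)^{-1/3}\,\Q^{2/3},&d=2,\\[1ex]
\dfrac12\av{\nabla\psi\cdot a\nabla\psi}\displaystyle\int_\R q''^2,&d\ge3.
\end{cases}
\]
For each $\nu>0$ there is $C_\nu$ such that, for all $\gamma\le1/C_\nu$ and all $R\ge1$,
\[
\big|\E\sigma_{\gamma,R}-\sigma_W+\mathsf c\,\gamma^\kappa\big|\le\nu\gamma^\kappa+\frac{C_\nu}R .
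\]
In particular, \eqref{E:intro} holds.
\end{theorem}

\begin{remark}[The exponents are attained]
If $d\ge3$, then $\mathsf c>0$ unless $\theta=P\cdot aP$ almost everywhere. For a planar checkerboard with i.i.d.\ values $(A_z,\Theta_z)$, conditioning on $a$ in \eqref{E:Q} gives $\Q\ge\E\Var(\Theta_0\,|\,A_0)$. So $\mathsf c>0$ whenever $\Theta_0$ is not a function of $A_0$. If $a=\mathrm{Id}$, then $\Q=\Var\Theta_0$. For periodic media $\Q=0$, so the term of order $\gamma^{4/3}$ is an effect of randomness.
\end{remark}

\begin{remark}[Joint limits]
The correction is visible in the cell problem for $\F_{\epsilon,\delta}$ as soon as $\epsilon\ll(\delta/\epsilon)^\kappa$. At leading order, the theorem gives $\E\sigma_{\gamma,R}\to\sigma_W$ as $\gamma\to0$ and $R\to\infty$, with no relation between the two. Together with the upper bound \cite[Theorem 2]{MW1}, this gives convergence in probability without the logarithmic condition, as anticipated in \cite{MW2}.
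\end{remark}

\subsection{Origin of the Exponents}
The following heuristic is not used in the proofs. Averaged across the transition layer, $\xi(\cdot/\gamma)$ acts on the interface as a random potential of strength $\gamma^{d/2}$. Bending the interface by its own width over a length $\lambda$ costs $\lambda^{-2}$ per unit area and gains $\gamma^{d/2}\lambda^{-(d-1)/2}$. In the plane these balance at $\lambda=\gamma^{-2/3}$, for a gain of $\gamma^{4/3}$. In higher dimensions more is gained by wrinkling the level sets on the scale $\gamma$, which yields $\gamma^2$.

\subsection{Outline of the Paper}
Section \ref{S:proof} gives the calibration identity on which everything rests, and splits Theorem \ref{T:main} into a lower and an upper bound. Section \ref{S:averaging} contains the estimates on the medium. Section \ref{S:relative} reduces the energy to a simpler functional. The two bounds are proved in Section \ref{S:three} for $d\ge3$ and in Section \ref{S:two} for $d=2$. The appendices treat lattice animals and the polymer constant.

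\subsection{Related Literature}
\subsubsection{Heterogeneous Allen--Cahn Energies}
For periodic media with $\delta\ll\epsilon$, the $\Gamma$-limit was identified in \cite{ABC,CFG,MW1}. Random media are treated in \cite{Woj,MW1,MW2}. Bounds on the periodic surface tension at $\delta=\epsilon$ appear in \cite{CFLV}. These works do not give the order of $\bar\sigma-\sigma_\gamma$, and we know of no earlier result that does. Our identity \eqref{E:calibration} is the Modica--Mortola completion of the square \cite{Modica}, with the corrected gradient $P$ in place of $e$. Like \cite{MW1}, we measure errors relative to the local energy. We then sum them along the interface instead of maximizing them over the sample.

\subsubsection{Interfaces in Weak Disorder}
The balance described above is Larkin's \cite{Larkin}. Kerstein and Ashurst \cite{KA} predicted a $4/3$ law for the speed of Huygens fronts in weakly random media, and Mayo and Kerstein \cite{MK} derived it by a reduction to the Burgers equation with white-in-time forcing. The minimization in \eqref{E:eW} is the action principle for that equation, with the action defined as in \cite{EKMS}. Ground states of related models are studied in \cite{BCK,DEHP,OP}. In the present problem the medium is not weak and the interface is not assumed to be a graph. Both features have to emerge from the analysis.

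\subsubsection{Quantitative Homogenization}
We use the corrector estimates of Armstrong, Kuusi and Mourrat \cite{AKM} and the large-scale Lipschitz estimate of Armstrong and Smart \cite{AS}. The field $\eta$ is more local than $\nabla\phi$. This is the phenomenon behind the additive quantity of \cite{AKM} and the homogenization commutator of \cite{DGO}.

\subsection{Notation and Terminology}
We use orthonormal coordinates $(x_1,\dots,x_{d-1},s)$ adapted to $Q_R$, where $s=x\cdot e$. Vectors orthogonal to $e$ are called tangential. We write $\zeta^\gamma=\zeta(\cdot/\gamma)$ and $k_\ell=\ell^{-d}k(\cdot/\ell)$.

Fix a radial Schwartz function $\Phi$ whose Fourier transform is supported in the unit ball and equals $1$ near the origin. Then $\Phi_\ell*\E\zeta=\av\zeta$ for stationary $\zeta$ and $\ell\ge1$, because $\E\zeta$ is periodic.

Let $\|\cdot\|_m$ be the norm of $L^m(\mathbb P)$. We write $Y=\OO(\ell^\alpha)$ if $\|Y\|_m\le C_{m,\varsigma}\ell^{\alpha+\varsigma}$ for all $m<\infty$ and $\varsigma>0$. We write $Y=\OO(\gamma^\alpha)$ for the analogous bound by $\gamma^{\alpha-\varsigma}$. The same arbitrarily small loss is allowed in $\OO(1)$, and in $\gamma$ whenever $Y$ depends on $\gamma$. For a field, such a bound is meant pointwise and uniformly in the point. The words ``in $L^n$'' mean that it holds for the $L^n$ norms on unit cubes. Constants never depend on $\gamma$ or $R$.

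\section{Proof of Theorem \ref{T:main}}\label{S:proof}

For $u$ with values in $[-1,1]$, put $D=\nabla u-g(u)P^\gamma$. Expanding the square gives
\begin{equation}\label{E:calibration}
\tfrac12a^\gamma\nabla u\cdot\nabla u+\theta^\gamma W(u)=j^\gamma\cdot\nabla G(u)+\tfrac12D\cdot a^\gamma D+W(u)\xi^\gamma .
\end{equation}
The first term on the right is a null Lagrangian and produces $\sigma_W$. The correction is decided by the competition between the other two.

We need a class of functions whose energy cannot concentrate on exceptional regions. Let $\square_z$ be the closed unit cube centered at a point $z$ with integer coordinates. A set of such points is \emph{connected} if the union of its cubes is connected. For $Y_z\ge0$ define
\[
\NN(Y)=\sup\Big\{\frac1{|A|}\sum_{z\in A}Y_z\ \Big|\ A\text{ finite and connected},\ 0\in A\Big\}.
\]
Let $\mathcal Z=\{z:|z_i|\le R/2+6\text{ for }i<d\}$.

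\begin{definition}
A random $u\in H^1_{\rm loc}(\R^d;[-1,1])$ is \emph{admissible} if $u=q(s)$ outside $Q_R$, if $\E\F_\gamma(u;Q_R)<\infty$, and if there is a deterministic $C$ such that
\begin{equation}\label{E:adm}
\sum_{z\in\mathcal Z}Y_z\sup_{\square_z}W(u)\le C\NN(Y)R^{d-1}\qquad\text{for every }Y\ge0 .
\end{equation}
Constants below may depend on this $C$.
\end{definition}

\begin{prop}\label{P:adm}
A measurably chosen minimizer for $\sigma_{\gamma,R}$, extended by $q(s)$, is admissible. So is any function $q(s+H)$ of finite expected energy with $H\in H_0^1(Q_R)$ and $|H|\le C$. In both cases the constant in \eqref{E:adm} is independent of $\gamma$ and $R$.
\end{prop}

This is proved in Appendix \ref{A:animals}. It is where the assumption $d\ge2$ is essential.

\begin{theorem}\label{T:lower}
Let $\nu>0$. For small $\gamma$, every admissible $u$ satisfies
\[
\E\F_\gamma(u;Q_R)\ge\big(\sigma_W-(\mathsf c+\nu)\gamma^\kappa\big)R^{d-1}-C_\nu R^{d-2}.
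\]
\end{theorem}

\begin{theorem}\label{T:upper}
Let $\nu>0$. For small $\gamma$, there is an admissible $u$ with
\[
\E\F_\gamma(u;Q_R)\le\big(\sigma_W-(\mathsf c-\nu)\gamma^\kappa\big)R^{d-1}+C_\nu R^{d-2}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Apply Theorem \ref{T:lower} to a minimizer, which is allowed by Proposition \ref{P:adm}. Use the function of Theorem \ref{T:upper} as a competitor.
\end{proof}

\section{Averaging}\label{S:averaging}

In this section lengths are measured in the units of the medium. Put $\mu=\frac12\min\{d,3\}$.

\subsection{Preliminaries from Homogenization Theory}
We use two published results.

First, by \cite[Theorem 1]{AKM}, the averages of $\nabla\phi_p$, $j_p-\bar ap$ and $P_p\cdot aP_p-p\cdot\bar ap$ against the heat kernel of $\bar a$ at time $\ell^2\ge1$ are bounded by $C_m\ell^{-d/2}$ in every $L^m(\mathbb P)$. The function $\Phi$ is the convolution of that kernel at time one with a Schwartz function. The corresponding bound for $\theta-1$ follows from independence. Therefore
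\begin{equation}\label{E:AKM}
\Phi_\ell*\big(\nabla\phi_p,\ j_p-\bar ap,\ P_p\cdot aP_p-p\cdot\bar ap,\ \xi\big)=\OO(\ell^{-d/2}).
\end{equation}

Second, by \cite{AS} and \cite[Proposition 3.1]{AKM}, there are random variables $\mathcal X(x)$, uniformly bounded in every $L^m(\mathbb P)$, such that
\begin{equation}\label{E:Lip}
\int_{B_3(x)}|\nabla f|^2\le\mathcal X(x)\fint_{B_\ell(x)}|\nabla f|^2\qquad\text{if }\ell\ge4\text{ and }\nabla\cdot a\nabla f=0\text{ in }B_\ell(x).
\end{equation}
In particular $P_p=\OO(1)$ in $L^2$.

Since $\xi$ need not be locally square integrable, we use the norm
\[
|\zeta|_x=\sup\Big\{\int|\zeta||f|\ \Big|\ f\in H_0^1(B_2(x)),\ \|\nabla f\|_{L^2}\le1\Big\}.
\]
It controls the $L^1$ and $H^{-1}$ norms on $B_1(x)$. Caccioppoli's inequality and local boundedness for the $a$-harmonic function $x\cdot e+\phi$ give $\|fP\|_{L^2}\le C\|P\|_{L^2(B_3(x))}\|\nabla f\|_{L^2}$. Hence
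\begin{equation}\label{E:mult}
\big||Y||P|\big|_x\le C\|Y\|_{L^2(B_2(x))}\|P\|_{L^2(B_3(x))},\qquad\text{and so}\qquad|\xi|_x=\OO(1).
\end{equation}
The same holds for $P_p$.

\begin{lemma}\label{L:LP}
Suppose $|\zeta|_x=\OO(1)$ and $\Phi_{\ell'}*\zeta=\OO(\ell'^{-\alpha})$ for $1\le\ell'\le\ell$, where $\alpha\ge0$. (For $\alpha=0$ the second hypothesis follows from the first.) Let $\mathsf m$ be a Fourier multiplier that is smooth off the origin and homogeneous of degree $-n\le-1$. Then
\[
\mathsf m(\zeta-\Phi_\ell*\zeta)=\OO(\ell^{(n-\alpha)_+})\quad\text{in }L^2 .
\]
\end{lemma}

\begin{proof}
The operator $\mathsf m(1-\Phi*)$ maps $H^{-1}$ to $L^2$, and its kernel is smooth and rapidly decaying off the origin. A partition of unity shows that it maps $\zeta$ to a field that is $\OO(1)$ in $L^2$. What remains is a dyadic sum of terms $\mathsf m(\Phi_{\ell'}-\Phi_{2\ell'})*\zeta$. On each of them $\mathsf m$ acts as convolution with a kernel of $L^1$ norm at most $C\ell'^n$.
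\end{proof}

Applied to $\nabla\phi$, the lemma gives $\phi-\Phi_\ell*\phi=\OO(1)$ in $L^2$, and then in $L^\infty$ by local boundedness. If $d\ge3$, the dyadic series converge as $\ell\to\infty$. They define stationary mean-zero fields $\phi$ and $b_0=\nabla\Delta^{-1}\xi$, with
\begin{equation}\label{E:low}
\Phi_\ell*\phi=\OO(\ell^{-1/2}),\qquad\Phi_\ell*b_0=\OO(\ell^{-1/2}).
\end{equation}
We put $\hat\phi=\phi$ if $d\ge3$, and $\hat\phi=\phi-\Phi_{1/\gamma}*\phi$ if $d=2$. Thus $\hat\phi$ is stationary and is $\OO(1)$ in $L^\infty$.

\subsection{Locality}
Given a ball $B_{8\ell}(x_0)$, primes refer to a medium that equals $(a,\theta)$ in this ball and is otherwise a conditionally independent copy. For any random variable $Y$,
\[
\big\|Y-\E[Y\,|\,\mathcal F(B_{8\ell}(x_0))]\big\|_m\le\|Y-Y'\|_m .
\]
A stationary field $\zeta$ that is $\OO(1)$ in $L^1$ is said to have \emph{exponent $\alpha$} if
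\[
\int f(\zeta-\zeta')=\OO(\ell^{d-\alpha})\qquad\text{whenever }\operatorname{supp}f\subset B_\ell(x_0)\text{ and }|f|+\ell|\nabla f|\le1 .
\]

\begin{lemma}\label{L:local}
\begin{enumerate}
\item[(i)] On $B_{2\ell}(x_0)$ we have $\nabla\phi-\nabla\phi'=\OO(\ell^{-\mu})$ in $L^2$, and $|\xi-\xi'|_x=\OO(\ell^{-\mu})$.
\item[(ii)] If $d\ge3$, then on $B_\ell(x_0)$ we have $\phi-\phi'=\OO(\ell^{-1/2})$ in $L^\infty$ and $b_0-b_0'=\OO(\ell^{-1/4})$ in $L^2$.
\item[(iii)] The field $\eta$ has exponent $1+\mu$. For $\ell\le1/\gamma$, the field $\hat\phi\xi$ has exponent $\mu$ and $\hat\phi^2\xi$ has exponent $\mu-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. If $d=2$, normalize $\Phi_\ell*\phi(x_0)=\Phi_\ell*\phi'(x_0)=0$. The difference $f_0=\phi-\phi'$ is $a$-harmonic in $B_{8\ell}(x_0)$. By \eqref{E:AKM}, \eqref{E:low} and Lemma \ref{L:LP} with $n=2$, on this ball
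\[
f_0=\Phi_\ell*f_0+\nabla\cdot F,\qquad\Phi_\ell*f_0=\OO(\ell^{1-\mu}),\qquad F=\OO(\ell^{2-\mu})\text{ in }L^2 .
\]
Let $\rho$ be a cutoff for $B_{6\ell}(x_0)$ in $B_{8\ell}(x_0)$. Caccioppoli's inequality gives $\|\rho^2\nabla f_0\|_{L^2}\le C\ell^{-1}\|\rho f_0\|_{L^2}$. Testing the decomposition with $\rho^2f_0$ therefore yields
\[
\|\rho f_0\|_{L^2}\le C\|\Phi_\ell*f_0\|_{L^2(B_{8\ell}(x_0))}+C\ell^{-1}\|F\|_{L^2(B_{8\ell}(x_0))} .
\]
Local boundedness, Caccioppoli's inequality and \eqref{E:Lip} now give the bounds on $f_0$ and $\nabla f_0$ in (i) and (ii). The bound on $\xi-\xi'=-(P+P')\cdot a\nabla f_0$ follows from \eqref{E:mult}.

For $b_0$, split the frequencies at the scale $\ell^{1/2}$. The low part is $\OO(\ell^{-1/4})$ by \eqref{E:low}. The high part of $b_0-b_0'$ is $\OO(\ell^{1/2}\ell^{-3/2})$, by (i) and the proof of Lemma \ref{L:LP}, since the kernel decays rapidly beyond the scale $\ell^{1/2}$.

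For (iii), we have $\eta-\eta'=-\nabla(\phi+\phi')\cdot a\nabla f_0$ in the ball. Since $f_0$ is $a$-harmonic,
\[
\int f(\eta-\eta')=\int(\phi+\phi')\nabla f\cdot a\nabla f_0=\OO(\ell^{d-1-\mu}).
\]
If $\ell\le1/\gamma$, then on $B_\ell(x_0)$ the function $\hat\phi-\hat\phi'$ is $\OO(\ell^{1-\mu})$ in $L^\infty$, and its gradient is $\OO(\ell^{-\mu})$ in $L^2$. With (i), this gives the claim for $\hat\phi^2\xi$. Finally,
\[
\hat\phi\xi-\hat\phi'\xi'=\hat\phi'(\xi-\xi')+(\hat\phi-\hat\phi')\xi .
\]
The first term is $\OO(\ell^{-\mu})$ in $L^1$. In the second, write $\xi=\Phi_\ell*\xi+\nabla\cdot F_1$, where $\Phi_\ell*\xi=\OO(\ell^{-1})$ and $F_1=\OO(1)$ in $L^2$ by Lemma \ref{L:LP}. Multiplying by $f$ and integrating by parts gives $\OO(\ell^{d-\mu})$.
\end{proof}

\subsection{Spatial Averages}
Fix a smooth $\pi\ge0$, supported in $B_d$, with $\sum_{k\in\Z^d}\pi(\cdot-k)=1$. For $\ell$ a power of two, define
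\begin{gather*}
\zeta^{[\ell]}=\sum_{k\in\Z^d}\pi(\cdot/\ell-k)\,\E\big[\zeta\,\big|\,\mathcal F(B_{8d\ell}(\ell k))\big],\\
[f]_\ell^2=\ell^d\sum_{k\in\Z^d}\sup_{B_{d\ell}(\ell k)}\big(|f|+\ell|\nabla f|\big)^2 .
\end{gather*}
The field $\zeta^{[\ell]}$ has range $C\ell$, is $\ell\Z^d$-stationary, and has the same expectation as $\zeta$. Also $[f]_{\ell'}\le C[f]_\ell$ for $\ell'\le\ell$.

\begin{lemma}\label{L:avg}
Let $\zeta$ have exponent $\alpha\ge0$ on scales up to $C\ell$. For deterministic $f$ and a Schwartz function $k$,
\begin{align}
k_\ell*(\zeta-\zeta^{[\ell]})&=\OO(\ell^{-\alpha}),\label{E:a1}\\
\int f(\zeta^{[2\ell]}-\zeta^{[\ell]})&=\OO(\ell^{d/2-\alpha})[f]_\ell,\label{E:a2}\\
\int f(\zeta^{[\ell]}-\E\zeta)&=\OO(\ell^{(d/2-\alpha)_+})[f]_\ell,\label{E:a3}\\
k_\ell*(\zeta-\E\zeta)&=\OO(\ell^{-\min\{\alpha,d/2\}}).\label{E:a4}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $f$ is supported in a ball of radius $C\ell$ and that $|f|+\ell|\nabla f|\le1$. By the definition of the exponent, both $\int f(\zeta-\zeta^{[\ell]})$ and $\int f(\zeta-\zeta^{[2\ell]})$ are $\OO(\ell^{d-\alpha})$. A partition of unity gives \eqref{E:a1}. It also gives \eqref{E:a2}, because centered variables with a bounded range of dependence satisfy $\|\sum Y_i\|_m\le C(\sum\|Y_i\|_m^2)^{1/2}$ for $m\ge2$. The same inequality gives \eqref{E:a3} for $\ell=1$, and summing \eqref{E:a2} gives it in general. Finally, \eqref{E:a4} follows from \eqref{E:a1} and \eqref{E:a3}.
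\end{proof}

\subsection{Gaussian Coupling in the Plane}

\begin{lemma}\label{L:coupling}
Let $d=2$. The limit \eqref{E:Q} exists. Let $\ell\ge\gamma^{-9/10}$ be a power of two. On an extension of the probability space there is a white noise $\mathsf W_0$ such that the pair consisting of the medium and $\mathsf W_0$ has range $C/\gamma$, and for all deterministic $f$
\[
\int f(\eta^{[\ell]}-\E\eta)=\sqrt\Q\int f\,d\mathsf W_0+\OO(\gamma^{1/100})[f]_\ell .
\]
\end{lemma}

\begin{proof}
For a power of two $\ell_1$, the field $\zeta=\eta^{[\ell_1]}-\E\eta$ has finite range. So the limit \eqref{E:Q} exists for $\zeta$; call it $\Q_1$. Since $\eta$ has exponent $2$, estimates \eqref{E:a1} and \eqref{E:a2} show that the normalized standard deviations in \eqref{E:Q} for $\eta$ and for $\zeta$ differ by $\OO(\ell_1^{-1})$ as $n\to\infty$. Hence $\Q$ exists and $|\sqrt\Q-\sqrt{\Q_1}|=\OO(\ell_1^{-1})$.

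Now let $\ell_1,\ell_2,\ell_3$ be powers of two comparable to $\gamma^{-1/100}$, $\gamma^{-1/4}$ and $\gamma^{-1/2}$. By \eqref{E:a2}, replacing $\eta^{[\ell]}-\E\eta$ by $\zeta$ costs $\OO(\ell_1^{-1})[f]_\ell$. For bounded $f$, independence gives
\begin{equation}\label{E:crude}
\Big\|\int f\zeta\Big\|_m\le C\ell_1^2\Big(\sum\sup f^2\Big)^{1/2},
\end{equation}
where the sum runs over lattice squares of side $\ell_1$.

Tile the plane by lattice squares $V$ of side $\ell_3$, and tile each $V$ by $n=(\ell_3/\ell_2)^2$ squares $S$ of side $\ell_2$. Let $Z_S$ be the integral of $\zeta$ over $S$ with a boundary strip of width $C\ell_1$ removed. The $Z_S$ are i.i.d., with
\[
\|Z_S\|_m\le C\ell_1\ell_2,\qquad\Var Z_S=\Q_1\ell_2^2+O(\ell_1^3\ell_2).
\]
Put $Z_V=\sum_{S\subset V}Z_S$, and let $x_V$ be the center of $V$. By \eqref{E:crude},
\[
\int f\zeta=\sum_Vf(x_V)Z_V+\OO\big(\ell_1\ell_3/\ell+\ell_1^{3/2}\ell_2^{-1/2}\big)[f]_\ell .
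\]

Sakhanenko's theorem \cite{Sak} states that, for $m>2$, a sum of independent centered variables $X_i$ can be coupled to a centered Gaussian of the same variance so that the $m$-th moment of the difference is at most $C_m\sum\E|X_i|^m$. On the line, the quantile coupling is optimal for all $m$ at once. Using it separately in each $V$, we obtain independent standard Gaussians $\mathsf g_V$ with
\[
\big\|Z_V-(\Var Z_V)^{1/2}\mathsf g_V\big\|_m\le C_mn^{1/m}\ell_1\ell_2 .
\]
Hence the variables $Z_V-\sqrt\Q\,\ell_3\mathsf g_V$ are independent, centered, and $\OO(\gamma^{1/100}\ell_3)$. With independent extra randomness in each $V$, complete the $\mathsf g_V$ to a white noise with $\mathsf W_0(V)=\ell_3\mathsf g_V$. The errors sum to $\OO(\gamma^{1/100})[f]_\ell$. Replacing $f(x_V)$ by $f$ in the Gaussian integral costs $\OO(\ell_3/\ell)[f]_\ell$.
\end{proof}

\section{Relative Error Estimates}\label{S:relative}

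From now on the unit of length is the interface width, and we omit the superscript $\gamma$ from $a$, $P_p$, $j_p$ and $\xi$ inside integrals. Let $\tau=10^{-3}$, let $\ell$ be a power of two comparable to $\gamma^{\tau/10-1}$, and put
\[
r=\gamma\ell\approx\gamma^{\tau/10},\qquad\lambda=\gamma^{-2/3+\tau},\qquad\zeta_r=\Phi_r*\zeta^\gamma .
\]
Let $\Pi_i$ denote averaging in the variable $x_i$ over the intervals of the grid $\lambda\Z$. If $d=2$, let $\mathsf W$ be the white noise $\mathsf W(A)=\gamma\mathsf W_0(A/\gamma)$, and include the extra randomness of Lemma \ref{L:coupling} in the $\sigma$-algebras $\mathcal F(\cdot)$.

\subsection{Summation along the Interface}
Call a family $(Y_z)$ \emph{quasi-local} if there are $c,C>0$ such that
\[
\big\|Y_z-\E[Y_z\,|\,\mathcal F(B_L(z/\gamma))]\big\|_m\le C_m\gamma^{-C}L^{-c}\qquad\text{for all }z,\ m<\infty,\ L\ge1 .
\]

\begin{lemma}\label{L:animal}
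If $Y\ge0$ is quasi-local and $Y_z=\OO(\gamma^\alpha)$, then $\NN(Y)=\OO(\gamma^\alpha)$.
\end{lemma}

The proof is in Appendix \ref{A:animals}. We apply the lemma to the norms of various fields on the cubes $\square_z$. By Lemma \ref{L:local}, resampling at distance $L$ changes $\nabla\phi_p$, $\hat\phi_p$, $\xi$ and $b_0$ by at most $\gamma^{-C}L^{-c}$ in their local norms. (For $\hat\phi_p$ with $d=2$, use the gradient bound, Poincar\'e's inequality and local boundedness.) All moments are finite. So this property is preserved by sums, products, Lipschitz functions, the operators of Lemma \ref{L:LP}, and integration against kernels that decay rapidly beyond a scale $\gamma^{-C}$. Every field to which we apply Lemma \ref{L:animal} is built in this way from the fields just listed, from $\mathsf W$, and from fields of range at most $\gamma^{-C}$. We will not repeat this.

\subsection{Removing the Corrector}
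Let $\varphi_p$ be a smooth truncation of $\gamma\hat\phi_p^\gamma$. It agrees with $\gamma\hat\phi_p^\gamma$ where the latter has modulus at most $\gamma^{1/2}$, and $|\varphi_p|\le2\gamma^{1/2}$. By Chebyshev's inequality, the truncation changes the function and its gradient by $\OO(\gamma^M)$ for every $M$. Together with \eqref{E:AKM} this gives
\begin{equation}\label{E:varphi}
\varphi_p=\OO(\gamma)\text{ in }L^\infty,\qquad\nabla\varphi_p-(\nabla\phi_p)^\gamma=\OO(\gamma^\mu)\text{ in }L^2 .
\end{equation}

Let $T_t$ be the flow of $g$ on $[-1,1]$, so that $T_t(q(s))=q(s+t)$. Fix a cutoff $0\le\chi(x_1,\dots,x_{d-1})\le1$, with derivatives bounded uniformly in $R$, that equals $1$ where $\max|x_i|\le R/2+4$ and vanishes where $\max|x_i|\ge R/2+5$. Write $\ic f=\int_{\R^d}\chi f$. For admissible $u$ define
\[
v=T_{-\varphi}(u),\qquad E=\nabla v-g(v)e,\qquad\D=\frac12\ic E\cdot aE .
\]
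Since $g(u)/g(v)=1+O(\gamma^{1/2})$, the function $v$ also satisfies \eqref{E:adm}. In particular $\ic W(v)\le CR^{d-1}$.

We write $A\preceq B$ if, for some $c>0$,
\[
\E(A-B)\le C\gamma^c\big(\E\D+\gamma^\kappa R^{d-1}\big)+CR^{d-2}.
\]
We write $A\simeq B$ if $A\preceq B$ and $B\preceq A$, and we call $A$ \emph{negligible} if $A\simeq0$. Lemma \ref{L:animal}, \eqref{E:adm} and the Cauchy--Schwarz inequality give two rules:
\begin{align}
\ic W(v)|Y|&\simeq0&&\text{if }Y=\OO(\gamma^\alpha)\text{ in }L^1\text{ with }\alpha>\kappa,\label{R1}\\
\ic g(v)|E||Y|&\simeq0&&\text{if }Y=\OO(\gamma^\alpha)\text{ in }L^2\text{ with }\alpha>\kappa/2.\label{R2}
\end{align}

Let $K$ be $W$ times a smooth function on $[-1,1]$, and define $K_0=K$ and $K_{n+1}=gK_n'$. Each $K_n$ has the same form, so $|K_n|\le CW$ and $|K_n'|\le Cg$. If $\E\|Y\|_{L^1(\square_z)}\le C$ for all $z$, integration by parts gives a third rule:
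\begin{equation}\label{R3}
\ic K(v)\nabla\cdot Y\simeq-\ic K'(v)E\cdot Y-\ic K_1(v)\,e\cdot Y .
\end{equation}
The omitted term contains $\nabla\chi$. It is $O(R^{d-2})$ in expectation, because $W(v)\le Ce^{-c|s|}$ outside $Q_R$. Note that the last integral in \eqref{R3} vanishes if $Y$ is tangential.

We will also use the following fact. If $\zeta$ is stationary and integrable and $k$ is a Schwartz function, then
\begin{equation}\label{E:periodic}
\E\ic k(s)\zeta^\gamma=\av\zeta R^{d-1}\int k+O(\gamma^3R^{d-1}+R^{d-2}).
\end{equation}
This holds because $\E\zeta$ is periodic and $\chi k$ is smooth.

\subsection{The Reduced Energy}
Put
\[
b=b_0+\av{\phi\xi}e\quad(d\ge3),\qquad N=\gamma\sqrt\Q\,\Pi_1(\Phi_r*\mathsf W)\quad(d=2).
\]

\begin{prop}\label{P:reduced}
For admissible $u$,
\[
\F_\gamma(u;Q_R)-\sigma_WR^{d-1}\simeq
\begin{cases}
\D-\gamma\displaystyle\ic W'(v)E\cdot b^\gamma,&d\ge3,\\[2ex]
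\D+\displaystyle\ic W(v)N,&d=2.
\end{cases}
\]
\end{prop}

\begin{proof}
\textit{Step 1 (Calibration).} We integrate \eqref{E:calibration} against $\chi$. The left side gives $\F_\gamma(u;Q_R)+O(R^{d-2})$. Since $G(u)-G(q(s))\in H_0^1(Q_R)$ and $j$ is divergence free, \eqref{E:periodic} gives
\[
\ic j\cdot\nabla G(u)=\ic q'(s)^2\,j\cdot e\simeq\sigma_WR^{d-1}.
\]
By the chain rule,
\[
D=\frac{g(u)}{g(v)}E+g(u)\big(\nabla\varphi-(\nabla\phi)^\gamma\big).
\]
Since $\mu>\kappa/2$, it follows from \eqref{E:varphi}, \eqref{R1} and \eqref{R2} that $\frac12\ic D\cdot aD\simeq\D$. Finally, Taylor's formula for $W(u)=W(T_\varphi v)$ and \eqref{R1} give
\begin{equation}\label{E:Taylor}
\ic W(u)\xi\simeq\sum_{k=0}^2\frac{\gamma^k}{k!}\ic W_k(v)(\hat\phi^k\xi)^\gamma .
\end{equation}

\textit{Step 2 (High frequencies).} Let $\zeta=\hat\phi^k\xi$, and define
\[
Y_n=(\partial_s\Delta^{-1})^n\nabla\Delta^{-1}(\zeta^\gamma-\zeta_r).
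\]
Then $\nabla\cdot Y_0=\zeta^\gamma-\zeta_r$ and $\nabla\cdot Y_{n+1}=e\cdot Y_n$. After rescaling, Lemma \ref{L:LP} gives $Y_n=\OO(r^{n+1})$ in $L^2$. If $k=0$, it gives the better bound $Y_n=\OO(\gamma r^n)$, by \eqref{E:AKM}. Choose $M$ with $r^M\le\gamma^3$. Applying \eqref{R3} $M$ times, and then \eqref{R1}, we get
\[
\ic K(v)(\zeta^\gamma-\zeta_r)\simeq\sum_{n<M}(-1)^{n+1}\ic K_n'(v)E\cdot Y_n .
\]
Take $K=W_k$ and multiply by $\gamma^k$. Every term except the one with $k=n=0$ then involves a field that is $\OO(\gamma r)$, so it is negligible by \eqref{R2}. The remaining term is $-\ic W'(v)E\cdot Y_0$, with $Y_0=\OO(\gamma)$. It is negligible if $d=2$. If $d\ge3$, then \eqref{E:low} and \eqref{R2} allow us to replace $Y_0$ by $\gamma b_0^\gamma$.

\textit{Step 3 (Low frequencies, $k=1,2$).} By Lemma \ref{L:local}(iii) and \eqref{E:a4},
\[
\gamma^k\big((\hat\phi^k\xi)_r-\av{\hat\phi^k\xi}\big)=\OO(\gamma^{1+\mu}r^{-\mu})\qquad(k=1,2).
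\]
By \eqref{R1}, these fields may be replaced by their means. Since $\chi$ does not depend on $s$,
\[
\ic W_k(v)=\ic W_{k-1}'(v)\,e\cdot(\nabla v-E)=-\ic W_{k-1}'(v)\,e\cdot E .
\]
So the term $k=2$ is negligible. The term $k=1$ becomes $-\gamma\av{\hat\phi\xi}\ic W'(v)\,e\cdot E$. This is negligible if $d=2$, and it completes $b_0$ to $b$ if $d\ge3$.

\textit{Step 4 (Low frequencies, $k=0$).} It remains to treat $\ic W(v)\xi_r$. The field $z_r=\Phi_r*(j^\gamma-\bar ae)$ is divergence free, has expectation zero, and is $\OO((\gamma/r)^\mu)$. We have
\[
2\ic W(v)\,e\cdot z_r=\ic z_r\cdot\nabla G(v)-\ic g(v)E\cdot z_r\simeq0 .
\]
Indeed, in the first integral $v$ may be replaced by $q(s)$ at a cost of $O(R^{d-2})$, and the second is covered by \eqref{R2}. So by \eqref{E:xieta} we may replace $\xi_r$ by $\eta_r$. By \eqref{E:a1} and \eqref{R1}, we may then replace $\eta_r$ by $\tilde\eta=(\eta^{[\ell]})_r$, because the difference is $\OO((\gamma/r)^{1+\mu})$.

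Apply \eqref{E:a3} with $f$ the convolution of $\Phi_\ell$ and the uniform probability measure on a segment or a rectangle. It shows that the average of $\tilde\eta$ over a segment of length $A$, or over a rectangle of area $A$, is
\begin{equation}\label{E:rect}
\OO\big((\gamma/r)^\mu A^{-1/2}\big).
\end{equation}
Write $\tilde\eta-\Pi_1\tilde\eta=\partial_1Y$, where $Y$ vanishes for $x_1\in\lambda\Z$. By \eqref{E:rect}, $Y=\OO((\gamma/r)^\mu\lambda^{1/2})$. The exponent of $\gamma$ here exceeds $\kappa/2$ in every dimension. The direction $x_1$ is tangential, so \eqref{R3} and \eqref{R2} give
\[
\ic W(v)\tilde\eta\simeq\ic W(v)\,\Pi_1\tilde\eta .
\]

If $d\ge3$, repeat this in the variable $x_2$, where the primitive is $\OO((\gamma/r)^{3/2})$. What is left is $\Pi_2\Pi_1\tilde\eta=\OO((\gamma/r)^{3/2}\lambda^{-1})$. The exponent exceeds $2$, so \eqref{R1} applies.

If $d=2$, the value of $\Pi_1\tilde\eta$ at a point is $\int f(\eta^{[\ell]}-\E\eta)$ for an $f$ with $[f]_\ell\le C\gamma(r\lambda)^{-1/2}$. Lemma \ref{L:coupling} gives
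\[
\Pi_1\tilde\eta-N=\OO\big(\gamma^{1+1/100}(r\lambda)^{-1/2}\big).
\]
The exponent exceeds $4/3$, so \eqref{R1} applies again.
\end{proof}

\section{Dimensions Three and Higher}\label{S:three}

\subsection{The Second-Order Corrector}
The field $b$ is stationary and square integrable, and $\nabla\cdot b=\xi$. Since $\av{b_0\cdot\nabla\phi}=-\av{\phi\xi}$, we have $\av{b\cdot P}=0$. The Lax--Milgram lemma gives a unique stationary mean-zero gradient $\nabla\psi$ for which
\[
z_*=-a\nabla\psi-b
\]
is divergence free. This is the field in Theorem \ref{T:main}. Put $\mathsf E=\av{\nabla\psi\cdot a\nabla\psi}$.

Stationary divergence-free fields are orthogonal to stationary mean-zero gradients. Hence
\[
\av{z_*}\cdot e=\av{z_*\cdot P}=-\av{\nabla\psi\cdot j}-\av{b\cdot P}=0 .
\]
By the Weyl decomposition \cite[Chapter 7]{JKO}, $z_*-\av{z_*}$ is a limit in mean square of fields $\nabla\cdot S$ with $S$ stationary and skew-symmetric. By truncating, taking conditional expectations and mollifying, we may take $S$ to be bounded and Lipschitz and to depend on the medium only within a finite distance. In the same way, $-\nabla\psi$ is a limit of gradients of bounded Lipschitz stationary functions.

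\subsection{Proof of Theorem \ref{T:lower} for $d\ge3$}
Choose $z=\av{z_*}+\nabla\cdot S$ as above, such that
\[
\zeta=(b+z)\cdot a^{-1}(b+z)\qquad\text{satisfies}\qquad\av\zeta\le\mathsf E+\nu .
\]
Constants may now depend on $\nu$, except where they multiply $\nu$. We have
\[
\gamma\ic W'(v)E\cdot z^\gamma=\gamma\ic z^\gamma\cdot\nabla W(v)-\gamma\ic W_1(v)\,e\cdot z^\gamma\simeq0 .
\]
Indeed, the first integral on the right is a boundary term. In the second, $e\cdot z^\gamma$ is the divergence of $\pm\gamma S^\gamma e$, which is tangential because $S$ is skew. So \eqref{R3} and \eqref{R2} apply.

By Proposition \ref{P:reduced} and Young's inequality,
\begin{equation}\label{E:Young}
\F_\gamma(u;Q_R)-\sigma_WR^{d-1}\succeq\nu\D-\frac{\gamma^2}{2(1-\nu)}\ic W'(v)^2\zeta^\gamma .
\end{equation}

Choose $M$ with $\av{(\zeta-M)_+}\le\nu$. By Lemma \ref{L:local}(ii), both $(\zeta-M)_+$ and $\min\{\zeta,M\}$ have exponent $1/4$. For the first, \eqref{E:a4} gives
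\[
\int_{\square_z}(\zeta^\gamma-M)_+\le C\nu+\OO(\gamma^{1/4}).
\]
For the second, \eqref{E:a4} and Lemma \ref{L:LP} give
\[
\min\{\zeta^\gamma,M\}=\av{\min\{\zeta,M\}}+\OO((\gamma/r)^{1/4})+\nabla\cdot Y,\qquad Y=\OO(r)\text{ in }L^2 .
\]
Now use \eqref{E:adm} and \eqref{R1}--\eqref{R3}, with $K=W'^2$. We obtain
\[
\gamma^2\ic W'(v)^2\zeta^\gamma\preceq\gamma^2(\mathsf E+\nu)\ic W'(v)^2+C\nu\gamma^2R^{d-1}.
\]
Finally, $W'(v)^2=(gg'^2)(v)\,e\cdot(\nabla v-E)$, and therefore
\[
\gamma^2\ic W'(v)^2\simeq\gamma^2R^{d-1}\int_{-1}^1gg'^2=\gamma^2R^{d-1}\int_\R q''^2 .
\]
Insert these estimates in \eqref{E:Young}. For small $\gamma$, the terms $C\gamma^c\E\D$ in the negligible errors are absorbed by $\nu\E\D$. Since $\nu$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem \ref{T:upper} for $d\ge3$}
Choose a bounded Lipschitz stationary $\tilde\psi$, with $\nabla\tilde\psi$ so close to $-\nabla\psi$ that
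\[
\big\langle\tfrac12\nabla\tilde\psi\cdot a\nabla\tilde\psi-\nabla\tilde\psi\cdot b\big\rangle
=\big\langle\tfrac12\nabla\tilde\psi\cdot a\nabla\tilde\psi+\nabla\tilde\psi\cdot a\nabla\psi\big\rangle\le-\tfrac12\mathsf E+\nu .
\]
Let $\chi_0\in C_c^\infty(Q_R;[0,1])$ have bounded gradient and equal $1$ at distance at least $1$ from $\partial Q_R$. The function
\[
u=q\Big(s+\chi_0\big(\varphi+\gamma^2g'(q(s))\tilde\psi^\gamma\big)\Big)
\]
is admissible by Proposition \ref{P:adm}. The region $\{\chi_0\ne1\}$ contributes $O(R^{d-2})$ to the expectation of each term of the reduced energy. Where $\chi_0=1$,
\[
E=\gamma q''(s)(\nabla\tilde\psi)^\gamma+O(\gamma^2q'(s)),\qquad W'(v)=q''(s)+O(\gamma^2q'(s)).
\]
By \eqref{E:periodic}, $\E\D\le C\gamma^2R^{d-1}+CR^{d-2}$, and
\[
\E\Big[\D-\gamma\ic W'(v)E\cdot b^\gamma\Big]\le\gamma^2R^{d-1}\Big(-\frac{\mathsf E}2+\nu\Big)\int q''^2+C\gamma^3R^{d-1}+CR^{d-2}.
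\]
Proposition \ref{P:reduced} completes the proof. \qed

\section{Dimension Two}\label{S:two}

Write $t=x_1$, and let $e'$ be the corresponding unit vector. Let $p$ be the vector with $p\cdot e'=1$ and $e\cdot\bar ap=0$. With $\mathsf k=\det\bar a$, we have $\bar ap=\mathsf ke'$ and $p\cdot\bar ap=\mathsf k$. Put
\[
I=[-R/2-2,\,R/2+2],\qquad\mathsf M=\E\D+\gamma^{4/3}R+1 .
\]

\subsection{From Phase Fields to Paths}

\begin{lemma}\label{L:path}
Let $u$ be admissible. Let $h$ be a random $1$-Lipschitz function, supported in $I$, such that
\[
\E\int h'^2\le C\mathsf M,\qquad\E\ic\big|W(v)-w(s-h(t))\big|\le C\gamma^{-1}\mathsf M .
\]
Then $\ic W(v)N\simeq\gamma\sqrt\Q\,\BB(h)$.
\end{lemma}

\begin{proof}
The set of unit squares within distance $k$ of the graph of $h$ over $\operatorname{supp}\chi$, or of the corresponding part of the $t$-axis, is connected. It contains the origin and has at most $CkR$ elements. So Lemma \ref{L:animal} applies along the graph of $h$, and \eqref{E:adm} holds for $w(s-h)$ in place of $W(u)$.

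The Gaussian field $N$ has variance at most $C\gamma^2/(r\lambda)$. It is smooth in $s$ on the scale $r$ and piecewise constant in $t$. Hence $N=\OO(\gamma^{4/3-\tau})$ in $L^\infty$, and $(|N|-\gamma^{4/3-2\tau})_+=\OO(\gamma^2)$. By the second hypothesis and \eqref{R1},
\[
\ic W(v)N\simeq\ic w(s-h)N .
\]
The Fourier transform of $\Phi$ equals $1$ near the origin, so mollifying $w$ on the scale $r$ changes it by $O(r^M)$ for every $M$, in every Schwartz seminorm. The mollification in $s$ may therefore be dropped. The mollification in $t$ is applied before the block average $\Pi_1$, and dropping it changes that average only through the increments of $B$ within distance of order $r$ of the endpoints of a block. This changes $\int w(s-y)N\,ds$ by $\OO(\gamma/\lambda)=\OO(\gamma^{5/3-\tau})$, which is negligible.

Let $\hat B$ be the piecewise linear interpolation of $B$ in $t$ at the nodes $\lambda\Z$. We have shown that
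\[
\ic w(s-h)N\simeq\gamma\sqrt\Q\int\chi\,\partial_t\hat B(t,h(t))\,dt .
\]
Differentiating $\hat B(t,h(t))-\hat B(t,0)$, which vanishes outside $I$, gives
\[
\int\chi\,\partial_t\hat B(t,h)\,dt=\int\chi\,\partial_t\hat B(t,0)\,dt+\BB(h)+\int\partial_y(B-\hat B)(t,h)\,h'\,dt .
\]
The first term on the right has expectation zero. The field $\partial_y(B-\hat B)$ is $\OO(\lambda^{1/2})$ in $L^\infty$. By Lemma \ref{L:animal} and the Cauchy--Schwarz inequality, $\gamma$ times the last term has expected modulus at most
\[
C\gamma^{2/3+\tau/4}(R\,\mathsf M)^{1/2}\le C\gamma^{\tau/4}\mathsf M .\qedhere
\]
\end{proof}

\begin{lemma}\label{L:stiff}
If $\beta$ is a random function on $\R^2$ with $|\beta|+|\nabla\beta|\le C\gamma^{1/2}$, then
\[
\ic\beta^2g(v)^2\,P_p\cdot aP_p\simeq\mathsf k\ic\beta^2g(v)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{E:AKM} and Lemma \ref{L:LP}, $(P_p\cdot aP_p)^\gamma-\mathsf k=\OO(\gamma/r)+\nabla\cdot Y$ with $Y=\OO(\gamma)$ in $L^2$. Also $|\nabla(\beta^2g(v)^2)|\le C\gamma\big(W(v)+g(v)|E|\big)$. Integrate by parts and use \eqref{R1} and \eqref{R2}.
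\end{proof}

\begin{lemma}\label{L:oned}
Let $f\in H^1_{\rm loc}(\R;[-1,1])$ tend exponentially to $\pm1$ at $\pm\infty$. Put $n=\|f'-g(f)\|_{L^2}$ and $y=\sigma_W^{-1}\int(G(q)-G(f))$. Then
\[
\int\big|W(f)-w(\cdot-y)\big|\le C(n+n^2).
\]
\end{lemma}

\begin{proof}
Since $\int g(f)^2=\sigma_W-\int g(f)(f'-g(f))$, we have $\int g(f)^2\le2\sigma_W+n^2$. This proves the claim when $n$ is bounded below.

For small $n$, translate so that $f(0)=0$, and put $\Delta=f-q$. Choose $u_0<1$ such that $g'\le-c$ on $[u_0,1]$, and $s_0$ such that $q(s_0)>(1+u_0)/2$. Gronwall's inequality gives $|\Delta|\le Cn$ on $[0,s_0]$. Beyond $s_0$, as long as $f\ge u_0$,
\[
(\Delta^2)'\le-c\Delta^2+C(f'-g(f))^2 .
\]
So $|\Delta|\le Cn$ there, which keeps $f\ge u_0$ for all $s\ge s_0$, and $\|\Delta\|_{L^2(0,\infty)}\le Cn$. The negative half-line is treated in the same way. Finally,
\[
|W(f)-W(q)|+|G(f)-G(q)|\le C(g(q)+|\Delta|)|\Delta| .
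\]
Hence $\int|W(f)-w|+|y|\le Cn$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{T:lower} for $d=2$}
\textit{Step 1 (The height function).} Define
\[
\bar h(t)=\frac1{\sigma_W}\int\big(G(q(s))-G(v(t,s))\big)ds,\qquad\text{so that}\quad\sigma_W\bar h'=-\int g(v)\,E\cdot e'\,ds .
\]
Then $|\bar h(t)|\le C$ for $|t|\ge R/2$, and $\int\chi|\bar h'|\le C(R\D)^{1/2}$.

Let $\rho$ be a smooth even probability density on $[-1,1]$. On $I_0=[-R/2-1,R/2+1]$ put $h_0=\rho*\bar h$. Extend $h_0$ linearly so that it vanishes on $\partial I$, and by zero outside $I$. Lemma \ref{L:oned}, applied on each vertical line, and the bound on $\bar h'$ give
\begin{equation}\label{E:h0}
\ic\big|W(v)-w(s-h_0)\big|\le C\big((R\D)^{1/2}+\D+1\big).
\end{equation}

\textit{Step 2 (Elastic energy).} Let $\beta_*=\gamma^{1/2}$, let $\mathsf t(y)$ be the truncation of $y$ to $[-\beta_*,\beta_*]$, and put
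\[
\mathsf L(y)=y\,\mathsf t(y)-\tfrac12\mathsf t(y)^2,\qquad\beta=\rho*\big(\mathbf 1_{I_0}\mathsf t(h_0')\big).
\]
Then $|\beta|+|\beta'|\le C\gamma^{1/2}$, and $\beta$ is supported in $I$. Expanding the nonnegative $a$-square of $E+\beta g(v)P_p$ gives
\begin{equation}\label{E:dual}
\D\ge-\ic\beta g(v)E\cdot j_p-\frac12\ic\beta^2g(v)^2P_p\cdot aP_p .
\end{equation}

Since $j_p$ is divergence free, \eqref{E:AKM} and Lemma \ref{L:LP} give
\[
j_p^\gamma=\mathsf ke'+\OO(\gamma/r)+\nabla^\perp Y,\qquad Y=\OO(\gamma)\text{ in }L^2 .
\]
Because $g(v)E=\nabla G(v)-2W(v)e$, the curl of $\beta g(v)E$ is, up to sign,
\[
\beta'g(v)E\cdot e-2\beta W'(v)E\cdot e' .
\]
This is bounded by $Cg(v)|E|$. After an integration by parts, \eqref{R2} shows that the first term in \eqref{E:dual} is $\simeq\mathsf k\sigma_W\int\beta\bar h'$.

For the second term, use Lemma \ref{L:stiff} and the identity
\[
\int g(v)^2ds=\sigma_W-\int g(v)E\cdot e\,ds .
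\]
Since $\beta^2\le\gamma$, rule \eqref{R2} shows that this term is $\simeq-\frac12\mathsf k\sigma_W\int\beta^2$. By Jensen's inequality, $\int(\beta\bar h'-\frac12\beta^2)\ge\int_{I_0}\mathsf L(h_0')$. We conclude that
\begin{equation}\label{E:elastic}
\D\succeq\mathsf k\sigma_W\int_I\mathsf L(h_0') .
\end{equation}

\textit{Step 3 (Lipschitz truncation).} On $I$, let $h_1=\max\{h_0,-\beta_*\operatorname{dist}(\cdot,\partial I)\}$, and let $h$ be the largest $\beta_*$-Lipschitz function below $h_1$. Then $h\in H_0^1(I)$.

In each of these two modifications, consider a component $J$ of the set where the function is changed. The new function has slope $\pm\beta_*$ on $J$, with at most one turning point, and the old function has total variation at least $\beta_*|J|$ on $J$. Since $\mathsf L(y)\ge\beta_*|y|-\beta_*^2/2$, the old value of $\int_J\mathsf L$ is at least $\beta_*^2|J|/2$, which is the new value. Therefore
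\[
\frac12\int h'^2\le\int_I\mathsf L(h_0'),\qquad|\{h\ne h_0\}|\le4\gamma^{-1}\int_I\mathsf L(h_0').
\]
By \eqref{E:h0} and \eqref{E:elastic}, $h$ satisfies the hypotheses of Lemma \ref{L:path}.

\textit{Step 4 (Conclusion).} Proposition \ref{P:reduced}, Lemma \ref{L:path} and \eqref{E:elastic} give
\[
\F_\gamma(u;Q_R)-\sigma_WR\succeq\nu\D+\frac{(1-\nu)\mathsf k\sigma_W}2\int h'^2+\gamma\sqrt\Q\,\BB(h).
\]
By \eqref{E:scaling} below, the expectation of the last two terms is at least
\[
-(1-\nu)^{-1/3}\,\mathsf c\,\gamma^{4/3}(R+4).
\]
For small $\gamma$, the terms $C\gamma^c\E\D$ in the negligible errors are absorbed by $\nu\E\D$. The theorem follows. \qed

\subsection{Proof of Theorem \ref{T:upper} for $d=2$}
If $\Q=0$, take $h=0$ in the construction below. Otherwise, recall that $\BB$ is continuous on $H_0^1(0,T)$. By \eqref{E:eW} and monotone convergence, there are $T$ and finitely many functions $f_i\in C_c^\infty(0,T)$ such that
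\[
\E\min_i\Big\{\frac12\int f_i'^2+\BB(f_i)\Big\}\le-(\mathsf e_W-\nu)T .
\]
Let $L_c=\big(\mathsf k\sigma_W/(\gamma\sqrt\Q)\big)^{2/3}$. Place $\lfloor R/(TL_c)\rfloor$ disjoint intervals of length $TL_c$ in $[-R/2,R/2]$. On each of them, let $h$ be the translate of $f_i(\cdot/L_c)$ that minimizes the quantity in brackets below. Put $h=0$ elsewhere. By Brownian scaling,
\begin{equation}\label{E:choice}
\E\Big[\frac{\mathsf k\sigma_W}2\int h'^2+\gamma\sqrt\Q\,\BB(h)\Big]\le-\Big(1-\frac\nu{\mathsf e_W}\Big)\mathsf c\,\gamma^{4/3}R+C .
\end{equation}
Moreover $|h|\le C$, $|h'|\le C\gamma^{2/3}$ and $|h''|\le C\gamma^{4/3}$, with $C$ depending on $\nu$.

With $\chi_0$ as in Section \ref{S:three}, define
\[
H=h(p\cdot x)+h'(p\cdot x)\varphi_p,\qquad u=q\big(s+\chi_0(\varphi-H)\big).
\]
This $u$ is admissible. The region $\{\chi_0\ne1\}$ contributes $O(1)$ in expectation to the integrals below. Elsewhere $v=q(s-H)$ and $E=-g(v)\nabla H$.

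By \eqref{E:varphi}, $|\nabla H-h'(p\cdot x)P_p^\gamma|$ is bounded by a quasi-local field that is $\OO(\gamma^{4/3})$ in $L^2$. Since $p\cdot x=t+(p\cdot e)s$, we also have
\[
|H-h(t)|\le C\gamma^{2/3}(1+|s|),\qquad|h'(p\cdot x)^2-h'(t)^2|\le C\gamma^2|s| .
\]
Lemma \ref{L:stiff} therefore gives
\[
\D\simeq\frac{\mathsf k}2\ic g(v)^2h'(p\cdot x)^2\simeq\frac{\mathsf k\sigma_W}2\int h'^2 .
\]
In particular $\E\D\le C\gamma^{4/3}R+C$. Also $\ic|W(v)-w(s-h)|\le C\gamma^{2/3}R+C$, so Lemma \ref{L:path} applies. Proposition \ref{P:reduced} and \eqref{E:choice} complete the proof. \qed

\appendix

\section{Lattice Animals}\label{A:animals}

Lemma \ref{L:animal} is a version of the greedy lattice animal bound of Cox, Gandolfi, Griffin and Kesten \cite{CGGK}.

\begin{proof}[Proof of Lemma \ref{L:animal}]
\textit{Step 1.} Suppose that the $Y_z\in\{0,1\}$ are independent, with $\E Y_z\le\varpi$. If $\NN(Y)>t$, some connected $A\ni0$ contains $k>t|A|$ sites with $Y_z=1$. List them in the order in which they are first met by a walk around a spanning tree of $A$. This gives distinct $z_1,\dots,z_k$ with
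\[
\sum_{i=1}^k(1+|z_i-z_{i-1}|)\le Ck/t,\qquad z_0=0 .
\]
For $t\le1$, the number of such lists is at most
\[
e^{Ck}\Big(\sum_ze^{-t(1+|z|)}\Big)^k\le(Ct^{-d})^k .
\]
Summing over $k\ge1$ gives $\mathbb P(\NN>t)\le Ct^{-d}\varpi$. Since $\NN\le1$, it follows that $\E\NN^m\le C\varpi$ for $m>d$.

Now suppose only that $Y_z\in\{0,1\}$ is measurable with respect to $\mathcal F(B_{L/\gamma}(z/\gamma))$, where $L\ge1$. We then say that $Y$ has range $L$. Splitting the sites into $CL^d$ independent families gives $\|\NN\|_m\le CL^d\varpi^{1/m}$.

\textit{Step 2.} Let $Y\ge0$ have range $L$, and let $\varsigma>0$. Suppose that $\|Y_z\|_{m'}\le1$, where $m'=m(2+d/\varsigma)$. Apply Step 1 and Chebyshev's inequality to each term of
\[
Y\le L^\varsigma+\sum_{k\ge0}2^{k+1}L^\varsigma\,\mathbf 1_{\{Y>2^kL^\varsigma\}} .
\]
This gives $\|\NN(Y)\|_m\le CL^\varsigma$.

\textit{Step 3.} For quasi-local $Y$, let $Y^L$ be its conditional expectation with range $L$. Put $L_0=\gamma^{-C'}$. Then
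\[
Y\le Y^{L_0}+\sum_{k\ge0}\big|Y^{2^{k+1}L_0}-Y^{2^kL_0}\big| .
\]
By Step 2, the first term contributes $\OO(\gamma^\alpha)$ to $\NN(Y)$. The sum contributes at most $C\gamma^{-C}L_0^{-c/2}$, which is at most $C\gamma^\alpha$ if $C'$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:adm}]
The slab $\Sigma_k=\{z\in\mathcal Z:|z\cdot e|\le Ck\}$ is connected, contains $0$, and has at most $CkR^{d-1}$ elements. Since $W(q(s+H))\le Ce^{-c|s|}$, summing over $k$ proves the second assertion.

Let $u$ be a minimizer. By truncation, $|u|\le1$. By comparison with $q(s)$, $\F_\gamma(u;Q_R)\le CR^{d-1}$. By the De Giorgi--Nash--Moser theory, the extension of $u$ is continuous on $\R^d$. Put $\omega_z=\sup_{\square_z}(1-|u|)$, so that $\sup_{\square_z}W(u)\le C\omega_z^2$.

\textit{Step 1.} We claim that $\sum_{z\in\mathcal Z}\omega_z^2\le CR^{d-1}$. Since $|W'(u)|\le C(1-u^2)$, both functions $f=1\mp u\ge0$ solve an equation $-\nabla\cdot a^\gamma\nabla f=Vf$ in $Q_R$ with $|V|\le C$. Let $n\square_z$ denote the concentric dilate of $\square_z$. The local maximum principle up to the boundary \cite[Theorems 8.17 and 8.25]{GT} gives, for either sign,
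\[
\omega_z\le C\|1\mp u\|_{L^2(3\square_z)}+C\sup_{3\square_z\setminus Q_R}(1\mp q(s)).
\]
If $3\square_z\subset Q_R$, Poincar\'e's inequality and the bound $W(u)\ge c(1-|u|)^2$ show that the better sign gives
\[
\omega_z^2\le C\int_{3\square_z}\big(|\nabla u|^2+W(u)\big).
\]
Otherwise $u-q(s)$ vanishes on a fixed fraction of $5\square_z$. Choosing the sign of $z\cdot e$ and using Poincar\'e's inequality for $u-q(s)$, we get
\[
\omega_z^2\le C\int_{5\square_z}|\nabla u|^2+Ce^{-c|z\cdot e|}.
\]
Summing over $z$ proves the claim.

\textit{Step 2.} We claim that $\{|u|<1-\varsigma\}$ is connected for all small $\varsigma>0$. We use a cut-and-paste argument in the spirit of \cite{AF}. Let $\varsigma$ be so small that $W$ is strictly increasing on $[-1,-1+2\varsigma]$. Suppose that a component $U$ of $\{u>-1+\varsigma\}$ lies in $Q_R$. On $U$, replace $u$ by $\max\{-1,\,2(\varsigma-1)-u\}$. This does not increase $|\nabla u|$ or $W(u)$, and it strictly decreases $W(u)$ on a nonempty open set. That contradicts minimality.

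So every component meets $\{q(s)>-1+\varsigma\}\setminus Q_R$, which is connected because $d\ge2$. Hence $\{u>-1+\varsigma\}$ is connected. The same holds for $\{u<1-\varsigma\}$. These two open sets cover $\R^d$, so their intersection is connected by the Mayer--Vietoris sequence.

\textit{Step 3.} For $k\ge k_0$, put $A_k=\{z\in\mathcal Z:\omega_z>2^{-k}\}$. By Step 2, each point of $Q_R$ at which $|u|<1-2^{-k}$ is joined to $\partial Q_R$ within this set. Outside $Q_R$, the set lies in $\{|s|\le Ck\}$. So $A_k\cup\Sigma_k$ is connected and contains $0$. Consequently
\begin{align*}
\sum_{z\in\mathcal Z}Y_z\omega_z^2&\le C\sum_{k\ge k_0}4^{-k}\sum_{z\in A_k}Y_z\le C\NN(Y)\sum_{k\ge k_0}4^{-k}\big(|A_k|+kR^{d-1}\big)\\
&\le C\NN(Y)\Big(\sum_{z\in\mathcal Z}\omega_z^2+R^{d-1}\Big).
\end{align*}
Step 1 now gives \eqref{E:adm}.
\end{proof}

\section{The Polymer Constant}\label{A:polymer}

\begin{prop}
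The limit \eqref{E:eW} exists, and $0<\mathsf e_W<\infty$. For all $A,T>0$ and $k\ge0$,
\begin{equation}\label{E:scaling}
\E\inf_{h\in H_0^1(0,T)}\Big\{\frac A2\int h'^2+k\BB(h)\Big\}\ge-\mathsf e_W\,k^{4/3}A^{-1/3}\,T .
\end{equation}
\end{prop}

\begin{proof}
Let $E(T)$ be the expectation in \eqref{E:eW}. Subtracting a function of $y$ alone from $B$ does not change $\BB(h)$. So $\BB$ is stationary under translations in $t$, and it is additive under concatenation of paths. Hence $E$ is subadditive and nonincreasing, and $E(T)/T$ converges to its infimum $-\mathsf e_W$. This gives \eqref{E:scaling} for $A=k=1$. The general case follows by rescaling $t$ by $(A/k)^{2/3}$.

For a fixed $h\ne0$, the variable $\BB(h)$ is a nondegenerate centered Gaussian. Comparing $h$ with the zero path gives $E(T)<0$. So $\mathsf e_W>0$.

To prove finiteness, let $T$ be an integer. Then
\begin{align*}
\BB(h)+B(T,0)=\sum_{n=0}^{T-1}\Big(&B(n+1,h(n+1))-B(n,h(n+1))\\
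&-\int_n^{n+1}\big(\partial_yB(t,h)-\partial_yB(n,h)\big)h'\,dt\Big).
\end{align*}
Let $Y_{n,i}$ be the supremum over $(t,y)\in[n,n+1]\times[i,i+1]$ of
\[
|B(t,y)-B(n,y)|+|\partial_yB(t,y)-\partial_yB(n,y)|^2 .
\]
These variables have bounded moments. They are quasi-local with $\gamma=1$, because $w$ decays exponentially. By Lemma \ref{L:animal}, $\NN=\NN(Y)$ has moments of all orders. The graph of $h$ meets a connected set of at most $C(T+\int|h'|)$ squares. Therefore
\[
|\BB(h)+B(T,0)|\le\frac14\int h'^2+C\NN\Big(T+\int|h'|\Big)\le\frac12\int h'^2+CT(\NN+\NN^2).
\]
Taking expectations gives $E(T)\ge-CT$.
\end{proof}

\end{document}
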